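# Approximately counting knapsack solutions in time near-linear in $n+1/\varepsilon$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized $(1\pm\varepsilon)$-approximation for the number of solutions of a 0/1 knapsack instance with $n$ items and capacity $T$. It runs in time $(n+1/\varepsilon)\,\mathrm{polylog}(nT/\varepsilon)$. A second algorithm uses $(n+1/\varepsilon^2)\,\mathrm{polylog}(n/\varepsilon)$ word operations, however large $T$ is. Both build on the additive hashing of product sets that Amossen, Campagna and Pagh used to estimate the size of sparse matrix products.

## 1. Introduction

The input consists of nonnegative integers $w_1,\dots,w_n,T$ and $\varepsilon\in(0,1/2)$. For $x\subseteq[n]$ put $w(x)=\sum_{i\in x}w_i$, and let $N(t)=|\{x:w(x)\le t\}|$. The #P-hard problem #Knapsack asks for $N=N(T)$.

**Previous work.** Morris and Sinclair [MS] gave the first polynomial-time approximation scheme. The later bounds, omitting logarithmic factors, are as follows.

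| Authors | Time | Type |
|---|---|---|
| Dyer [D] | $n^{2.5}+n^2\varepsilon^{-2}$ | randomized |
| Gopalan et al. [G+] | $n^3\varepsilon^{-1}$ | deterministic |
| Gawrychowski, Markin, Weimann [GMW] | $n^{2.5}\varepsilon^{-1.5}$ | deterministic |
| Jin, Park, Saha [JPS] | $n^{2.4}\varepsilon^{-1.4}$ | deterministic |
| Feng, Jin [FJ] | $n^{1.5}\varepsilon^{-2}$ | randomized |
| Jin, Park, Saha, as reported in [CMMZ] | $n\varepsilon^{-2}$ | randomized |

The last entry answers the question in [FJ] about near-linear dependence on $n$. It leaves open whether the Monte Carlo factor $\varepsilon^{-2}$ can be beaten at the same time, and whether it must multiply $n$.

**Theorem 1.** A randomized algorithm outputs, with probability at least $2/3$, a number in $(1\pm\varepsilon)N$, using $(n+1/\varepsilon)\,\mathrm{polylog}(nT/\varepsilon)$ bit operations.

**Theorem 2.** The same guarantee is achievable with $(n+1/\varepsilon^2)\,\mathrm{polylog}(n/\varepsilon)$ operations on words of $O(\log(nT/\varepsilon))$ bits.

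Outputs are floating-point numbers. In the model of [FJ], where inputs have $O(\log(n/\varepsilon))$ bits, Theorem 1 gives time $\tilde O(n+1/\varepsilon)$ and improves every bound in the table. Theorem 2 improves $\tilde O(n\varepsilon^{-2})$ for all $T$. The logarithmic factors are large and not optimized.

The very recent preprint [CMMZ] announces an almost-linear-time algorithm. I have seen only part of its discussion of prior work and not its theorem, so I cannot compare the bounds. No proof below uses it.

**The idea.** Amossen, Campagna and Pagh [ACP] hash a pair by $h_1(a)-h_2(c)\bmod 1$. Because this hash is additive, the part of $A\times C$ that hashes into a short arc can be processed without expanding the product.

For Theorem 1 we hash the $n$-fold product $\{0,1\}^n$ by $\sum_{i\in x}w_i/P\bmod 1$, with $P$ random. Arcs of length about $\varepsilon$, at logarithmically many scales $P$, simulate the test $w(x)\le T$ with error $\varepsilon$ (§3). To make this error relative, we apply the test to a measure of total mass $O(N)$ (§4). Additivity lets us evaluate the result in near-linear time (§5). For Theorem 2 we apply the difference hash and sweep of [ACP] at every node of a tree (§6).

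**Conventions.** After trivial reductions, $1\le w_1\le\dots\le w_n\le T<\sum_i w_i$. Put
$$\ell=\lceil\ln(10^5n^2/\varepsilon)\rceil,\qquad \ell_T=\ell+\lceil\ln T\rceil,\qquad \mathrm e(s)=\exp(2\pi\sqrt{-1}\,s).$$
The notation $\tilde O$ hides powers of $\ell$, and $\tilde O_T$ hides powers of $\ell_T$. The letter $G$ denotes an independent standard Gaussian.

## 2. Preparation

### 2.1 Exponential tilting

For $\lambda>0$ and $I\subseteq[n]$, let $\mu_I$ include each $i\in I$ independently with probability $p_i=1/(1+e^{\lambda w_i})$. Put $Z_I=\prod_{i\in I}(1+e^{-\lambda w_i})$ and $g_t(s)=e^{\lambda(s-t)}\mathbf 1[s\le t]\in[0,1]$. Then
$$A_I(t):=\mathbb E_{x\sim\mu_I}\,g_t(w(x))=\frac{|\{x\subseteq I:w(x)\le t\}|}{Z_Ie^{\lambda t}}.\tag{1}$$
We omit the subscript when $I=[n]$, and write $\alpha=A(T)$. Thus $N=Ze^{\lambda T}\alpha$.

**Lemma 1.** In $\tilde O(n)$ word operations we can find, with probability $0.99$, a rational $\lambda\in[1/(100n^2T),\ell]$ for which $\alpha\ge e^{-\ell}$.

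*Proof.* Let $w^*$ be the weight of the first item whose prefix sum exceeds $T$, so $T<nw^*$. Let $F(\lambda)=\mu(w(x)\le T)$. If $\lambda\ge\ln(4n)/w^*$, then with probability at least $3/4$ only earlier items are chosen, so $F(\lambda)\ge3/4$. Also $|F'|\le\sum_iw_i/4\le n^2w^*/4$.

Binary search over the positive multiples of $h=1/(100n^2w^*)$, up to the first one above $\ln(4n)/w^*$. At each step estimate $F$ within $0.1$ by sampling, and compare with $1/2$. This yields $\lambda$ with $F(\lambda)\ge1/3$ such that $\lambda=h$ or $F(\lambda)\le2/3$. If $\lambda=h$, then $\alpha\ge e^{-hT}/3\ge1/4$.

Otherwise draw independent $x,x'\sim\mu$. With probability at least $2/9-1/20>1/10$, we have $w(x)\le T<w(x')$ and every $i\in x'$ has $\lambda w_i\le\ln(20n)$. Change $x$ into $x'$ one coordinate at a time. Just before the weight first exceeds $T$, the value of $g_T$ is at least $1/(20n)$. Each of the $n$ candidate hybrids has law $\mu$. Hence $\alpha\ge1/(200n^2)\ge e^{-\ell}$. ∎

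Fix such a $\lambda$ from now on.

### 2.2 Head and bulk

Put $D=8\ell^2$, $m=1000D^2\ell$ and $\tau=4e^{-5\ell}$. Note that $D\tau\le\alpha$.

Class $j$ consists of the items with $\lfloor D\lambda w_i\rfloor=j$. Choose an integer $r_j\in[me^{j/D},2me^{j/D}]$. The *head* $H$ contains the $r_j$ lightest and the $r_j$ heaviest items of each class $j$, or the whole class if it has at most $2r_j$ items. The other items form the *bulk* $B$. A class meeting $B$ has $e^{j/D}<n$, so $\lambda w_i\le\ln n+1\le\ell$ for $i\in B$.

At most $D\ell$ classes have $e^{j/D}\le n$, and each contributes at most $4m$ to $\sum_{i\in H}p_i$. All other classes together contribute at most $1$. Put $\kappa=30D\ell m$ and $\mathcal Z=\{z\subseteq H:|z|\le\kappa\}$. Chernoff's bound gives
$$\mu_H(z\notin\mathcal Z)\le2^{-\kappa}\le e^{-\ell}\alpha.\tag{2}$$

**Lemma 2.** For all $i\in B$ and all real $t$, $\ A_H(t\pm w_i)\le e^{2/D}A_H(t)+\tau$.

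*Proof.* Let $R$ be either the $r=r_j$ lightest or the $r$ heaviest items of the class of $i$. Let $X=|z\cap R|$ for $z\sim\mu_H$. Both $\mathbb EX$ and $\mathbb E(r-X)$ are at least $m/4$, and their ratio is within a factor $e^{1/D}$ of $e^{-\lambda w_i}$.

By Chernoff's bound, except with probability $\tau$, both $X$ and $r-X$ are within a factor $1\pm1/(4D)$ of their means. Every such typical value $k$ of $X$ satisfies
$$\frac{k+1}{r-k}\le e^{2/D-\lambda w_i},\qquad\frac{r-k+1}{k}\le e^{2/D+\lambda w_i}.$$
Let $N_k(t)$ count the $z\subseteq H$ with $w(z)\le t$ and $|z\cap R|=k$. When $R$ consists of the lightest items, double counting insertions of an element of $R$ gives
$$(r-k)N_k(t-w_i)\le(k+1)N_{k+1}(t).$$
When $R$ consists of the heaviest items, deletions give
$$kN_k(t+w_i)\le(r-k+1)N_{k-1}(t).$$
Sum over typical $k$ and apply (1). Atypical $k$ contribute at most $\tau$, since $g\le1$. ∎

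### 2.3 Summaries

We use a version of the sparsified counting functions of [G+, GMW]. Consider a finite set whose elements have weights and positive masses. A *$C$-summary* is a partition into *bundles*, each with a *label* no larger than the weight of any of its members, such that for every $t$
$$\text{mass with label}\le t\quad\le\quad C\cdot(\text{mass with weight}\le t).$$
By integration, every nonincreasing $\varphi\ge0$ then satisfies
$$\sum\text{mass}\cdot\varphi(\text{label})\le C\sum\text{mass}\cdot\varphi(\text{weight}).\tag{3}$$
There are three operations.

- **Union.** A disjoint union of $C$-summaries is a $C$-summary.
- **Product.** Let weights and labels add, and masses multiply. Pairing the bundles of a $C$-summary and a $C'$-summary gives a $CC'$-summary, by (3) applied twice.
- **Compression with parameter $\delta\le1$.** Sort the bundles by label. Take the first unprocessed bundle, and let $c$ be the cumulative mass up to and including it. Merge the following bundles into it, keeping its label, while the cumulative mass stays at most $(1+\delta)c$. Repeat. This multiplies $C$ by at most $1+\delta$, and leaves $O(1+\delta^{-1}\ln(\text{total mass}/\text{least mass}))$ bundles.

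**Lemma 3.** In $\tilde O(n)$ word operations we can split $H$ into $\tilde O(1)$ groups and build a $6$-summary of $\mathcal Z$, with unit masses and $\tilde O(1)$ bundles. The bundles are formed by $\tilde O(1)$ disjoint unions and products from families of the form "all $a$-subsets of one group", with $a\le\kappa$.

*Proof.* Rank the items of $H$ by weight. Cut them into consecutive groups, where a group starting at rank $r$ has $1+\lfloor r/(2\kappa)\rfloor$ items (the last may have fewer). There are $\Gamma=O(\kappa\ell)$ groups. Round each weight down to the least weight in its group.

We claim that rounding at most doubles the number of $z\in\mathcal Z$ of weight at most $t$. Delete the ranks in a random residue class modulo $2\kappa$. Each $z\in\mathcal Z$ survives with probability at least $1/2$. Renumber the surviving ranks consecutively. A surviving rank $s$, in a group starting at $r$, drops by at least $\lfloor s/(2\kappa)\rfloor\ge s-r$. So renumbering maps the surviving sets of rounded weight at most $t$ injectively to sets of true weight at most $t$. This proves the claim.

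Now process the groups in order. For each $k\le\kappa$, maintain a summary, for the rounded weights, of the $k$-subsets of the groups seen so far. To add a group, take the union over $a$ of the old summary for $k-a$ times the single bundle of all $a$-subsets of the new group. Then compress with $\delta=1/\Gamma$. Total masses are at most $n^\kappa$, so each summary has $\tilde O(1)$ bundles. Finally take the union over $k$. The overall factor is at most $2e<6$. ∎

## 3. A threshold test by additive hashing

The next lemma combines dyadic decomposition, as in range sketches [CM], with random aliasing, as in sparse Fourier transforms [HIKP].

**Lemma 4.** Let $M\ge1$ be an integer. There is a random trigonometric polynomial $\Psi(s)=\sum_\theta c_\theta\,\mathrm e(\theta s)$, with explicit coefficients, such that:

1. its frequencies lie in $5\ell_T$ progressions of the form $\{j/P:|j|\le M\ell_T\}$;
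2. $\sum_\theta|c_\theta|=O(\ell_T^2)$;
3. for every integer $s\in[0,nT]$, $\ \mathbb E\,|\Psi(s)-\mathbf 1[s\le T]|\le10\ell_T/M+3e^{-\ell_T}$.

*Proof.* Put $y=s-T-\frac12$, so $\frac12\le|y|\le e^{\ell_T}$. For integers $-\ell_T\le b<4\ell_T$ define
$$\phi_b(y)=\Pr[2^bG>y]-\Pr[2^{b+1}G>y].$$
The sum over $b$ telescopes, and $\frac12+\sum_b\phi_b(y)$ is within $2e^{-\ell_T}$ of $\mathbf 1[s\le T]$. Direct calculation gives $\|\phi_b\|_1\le2^b$, $\hat\phi_b(0)=0$, and
$$\hat\phi_b(\xi)=\frac{\exp(-2\pi^24^{b+1}\xi^2)-\exp(-2\pi^24^b\xi^2)}{2\pi\sqrt{-1}\,\xi}.$$

For each $b$ put $P_0=M2^b$ and draw $P$ uniformly from $[P_0,2P_0]$. Replace $\phi_b(y)$ by $\sum_{k\in\mathbb Z}\phi_b(y-kP)$, which depends only on the hash value $y/P\bmod1$. The expected absolute change is at most
$$\sum_{k\ne0}\frac1{P_0|k|}\int_{u/k\in[P_0,2P_0]}|\phi_b(y-u)|\,du\le\frac{2\|\phi_b\|_1}{P_0}\le\frac2M.$$
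Indeed, for fixed $u$ the relevant $k$ share a sign and are within a factor $2$ of each other, so $\sum1/|k|\le2$.

By Poisson summation, the replacement equals $\sum_jP^{-1}\hat\phi_b(j/P)\,\mathrm e(jy/P)$. For $j\ne0$, the $j$th coefficient has modulus at most $1/M$, and also at most $\exp(-\pi^2j^2/(2M^2))/(2\pi|j|)$. Dropping the terms with $|j|>M\ell_T$ therefore costs at most $e^{-\ell_T^2}$ per scale. Let $\Psi$ be $\frac12$ plus the sum of the truncated series. ∎

For a measure $\nu$ on the integers, write $\hat\nu(\theta)=\sum_s\nu(s)\,\mathrm e(\theta s)$. Lemma 4 estimates $\nu([0,T])$ from values of $\hat\nu$, with error proportional to the total mass of $\nu$. We next construct a $\nu$ whose total mass is $O(N)$.

## 4. A measure of mass $O(N)$

The function $N(t)$ can jump sharply just after $T$. We find a scale $\Delta$ on which it does not, such that the bulk weights are close to small multiples of one number at that scale.

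For $i\in B$, let $v_i$ be a power of two with $v_i\le p_i(1-p_i)\le4v_i$.

**Lemma 5.** In time $\tilde O_T(n)$ we can find rationals $\Delta\in[1/\ell,1/\lambda]$ and $W$, and integers $k_i\in[0,2\ell]$ for $i\in B$, such that, with $\delta_i=w_i-k_iW$,
$$N(T+\Delta)\le41N,\qquad|\delta_i|\le32\ell^4\Delta,\qquad\sum_{i\in B}v_ik_i\delta_i=0.$$

*Proof.* Call $u\in[0,1/\lambda]$ *short* if it is a signed sum of at most $D$ bulk weights, with repetitions allowed. Iterating Lemma 2 and averaging over the bulk gives $A(T+u)\le e^2(\alpha+D\tau)\le2e^2\alpha$. By (1), $N(T+u)\le2e^3N\le41N$. Also $N(T+1/\ell)=N$, since weights are integers. So we may take $\Delta=\max(u,1/\ell)$ for any short $u$. If $B$ is empty, take $u=W=0$.

Let $Q=2\ell$, and let $w_0\le\ell/\lambda$ be the largest bulk weight. By Dirichlet's theorem, each $i\in B$ has a reduced fraction $a_i/q_i\in[0,1]$ with $q_i\le Q$ and $|q_iw_i-a_iw_0|\le w_0/Q$. We find it by trying all denominators. The number $u_0=\max_i|q_iw_i-a_iw_0|$ is short.

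*Case 1: the least common multiple $q$ of the $q_i$ is at most $Q$.* Take $u=u_0$ and $k_i=a_iq/q_i$, so that $|w_i-k_iw_0/q|\le u_0$. Put
$$W=\sum v_ik_iw_i\Big/\sum v_ik_i^2.$$
This gives $\sum v_ik_i\delta_i=0$. Since $k_i\le k_i^2$, we have $|W-w_0/q|\le u_0$. Hence $|\delta_i|\le(Q+1)u_0$.

*Case 2: otherwise.* Take $W=0$ and all $k_i=0$. It suffices to find a short $u\ge w_0/(2Q^4)$. Suppose $u_0$ is smaller than this.

Add the $q_i$ one at a time until their least common multiple $q$ first exceeds $Q$. Then $q\le Q^2$. The corresponding fractions generate the cyclic group $\frac1q\mathbb Z/\mathbb Z$. Breadth-first search finds fewer than $q$ of them, with repetitions, whose sum is $a+1/q$ for an integer $0\le a<q$. Let $u$ be the sum of the corresponding weights minus $aw_0$. It has at most $2Q^2=D$ terms, and
$$|u-w_0/q|\le qu_0\le w_0/(2q).$$
Thus $w_0/(2Q^2)\le u\le1/\lambda$. ∎

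Put $\rho=\Delta/(4\ell)$ and $\omega(s)=\Pr[s+\rho G\le T+\Delta/2]$. Let $a(z)$ be the label of $z\in\mathcal Z$ in Lemma 3. Define $\nu$ by placing, for every $z\in\mathcal Z$ and $y\subseteq B$, mass $\omega(a(z)+w(y))$ at the point $w(z)+w(y)$.

**Lemma 6.** We have $|\nu([0,T])-N|\le2e^{-\ell}N$, and the total mass of $\nu$ is at most $252N$.

*Proof.* If $w(z)+w(y)\le T$, then $a(z)+w(y)\le T$, so the mass placed lies in $[1-e^{-\ell},1]$. By (1) and (2), at most $e^{-\ell}N$ solutions have their head part outside $\mathcal Z$. This proves the first claim.

For $u>\Delta$, the Gaussian tail bound and $\lambda\Delta\le1$ give
$$\omega(T+u)\le\exp(-2\ell^2u^2/\Delta^2)\le e^{-\ell-\lambda u}.$$
By (3), the total mass is at most
$$6\sum_x\omega(w(x))\le6\big(N(T+\Delta)+e^{-\ell}Ze^{\lambda T}\big)\le252N.\qquad∎$$

## 5. Evaluating the transform

In this section an error is *negligible* if it can be made at most $e^{-c\ell_T}$, for any prescribed constant $c$, by adjusting constants. We first recall the Taylor-series form of the nonuniform FFT [AD].

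**Lemma 7.** Let $|c_i|\le1$, let $\theta_i$ be real, and let $f_i\in\mathbb R^2$ have entries of size $\tilde O_T(1)$, for at most $n$ indices $i$. Let $\beta=\tilde O_T(1)$ and $M'=\tilde O_T(1/\varepsilon)$. After $\tilde O_T(n+M')$ preprocessing, we can evaluate
$$\sum_ic_i\,\mathrm e(j\theta_i+\xi\cdot f_i)$$
within $2^{-\beta}$ in time $\tilde O_T(1)$, for any integer $|j|\le M'$ and any $\xi$ with entries of size $\tilde O_T(1)$.

*Proof.* Take $M'$ to be a power of two, and write $\theta_i=(b_i+\eta_i)/M'$ with $b_i$ an integer and $|\eta_i|\le1$. The $i$th term is
$$c_i\,\mathrm e(jb_i/M')\,\mathrm e\big((j/M')\eta_i+\xi\cdot f_i\big).$$
The last argument has size $\tilde O_T(1)$, so a Taylor polynomial of degree $\tilde O_T(1)$ approximates the last factor well enough. Expand it into monomials in $j/M',\xi_1,\xi_2$. After summing over $i$, the coefficient of each monomial is, as a function of $j$, a discrete Fourier transform of length $M'$. Compute these $\tilde O_T(1)$ transforms by FFT with $\tilde O_T(1)$ bits of precision. ∎

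Define
$$J(\theta,t)=\mathbb E_{y\sim\mu_B,\,G}\big[\mathrm e(\theta w(y))\,g_t(w(y)+\rho G)\big].$$

**Lemma 8.** Fix one progression from Lemma 4, with $M=\tilde O_T(1/\varepsilon)$. After $\tilde O_T(n+1/\varepsilon)$ preprocessing, we can compute $J(\theta,t)$ with negligible error in time $\tilde O_T(1)$, for any $\theta$ in the progression and any rational $t$ with $\tilde O_T(1)$ bits.

*Proof.* Put $f_i=(k_i,\delta_i/\rho)$ for $i\in B$. Its entries have size at most $F=128\ell^5$. Let $(K,X)=\sum_{i\in y}f_i$, so that $w(y)=WK+\rho X$. Put $\sigma_a^2=\sum_iv_if_{i,a}^2$ for $a=1,2$. By the orthogonality in Lemma 5,
$$\|\xi\|^2:=\sum_iv_i(\xi\cdot f_i)^2=\sigma_1^2\xi_1^2+\sigma_2^2\xi_2^2.$$

*Step 1: a Fourier series.* By Bernstein's inequality, except with negligible probability, $(K,X+G)$ lies in a box in $\mathbb Z\times\mathbb R$ around its mean, with integer corners and side lengths $P_a=\Theta(\ell_T(\sigma_a+F))$. Extend the function $(k,x)\mapsto g_t(Wk+\rho x)$ periodically from this box. Its Fourier coefficients $c(\xi)$ have modulus at most $1$. They are indexed by the grid $\xi=(j_1/P_1,j_2/P_2)$, with $0\le j_1<P_1$ and $j_2\in\mathbb Z$.

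Averaging over $G$ makes the Fourier series absolutely convergent. Up to negligible error,
$$J(\theta,t)=\sum_\xi c(\xi)\,e^{-2\pi^2\xi_2^2}\,\Phi(\xi),\tag{4}$$
where
$$\Phi(\xi)=\prod_{i\in B}\big(1+p_i(\zeta_i-1)\big),\qquad\zeta_i=\mathrm e(\theta w_i+\xi\cdot f_i).$$
Since $|\Phi|\le1$, we may restrict to $|\xi_2|=O(\ell_T)$. This leaves $\tilde O_T(n)$ terms.

Any single $c(\xi)$ is computable in time $\tilde O_T(1)$. For fixed $k$, the integral over $x$ is a difference of two endpoint values divided by $\lambda\rho-2\pi\sqrt{-1}\,\xi_2$. This denominator has modulus at least $\lambda\rho\ge e^{-O(\ell_T)}$. The endpoint values have modulus at most $1$, and are geometric in $k$ on each of at most two ranges of $k$. Sum each geometric series by repeated doubling, starting from its larger end.

*Step 2: few terms matter, and we can find them.* Put
$$U(\xi)=\Big(\sum_iv_i|\zeta_i-1|^2\Big)^{1/2}.$$
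Since $|\zeta_i-1|^2=2-2\operatorname{Re}\zeta_i$, Lemma 7 evaluates $U$. The identity $|1+p(\zeta-1)|^2=1-p(1-p)|\zeta-1|^2$ gives $|\Phi|\le e^{-U^2/2}$. Call $\xi$ *live* if $U(\xi)\le R$, where $R\ge1$ is a large constant times $\sqrt{\ell_T}$. The other terms of (4) are negligible in total.

Cover the frequency range by $\tilde O_T(1)$ squares of side $1/(4F)$. For $\xi,\xi'$ in one square, $|(\xi-\xi')\cdot f_i|\le1/2$. For $|s|\le1/2$ we have $4|s|\le|\mathrm e(s)-1|\le2\pi|s|$. The triangle inequality therefore gives
$$|U(\xi)-U(\xi')|\le2\pi\|\xi-\xi'\|,\qquad4\|\xi-\xi'\|\le U(\xi)+U(\xi').\tag{5}$$

In each square, maintain a center and a radius $r$ such that all live points of the square are within distance $r$ of the center. Initially any center and $r=\sqrt n$ will do. While $r>4R$, do the following.

- Take $O(1)$ points of the square forming an $r/7$-net of its part within distance $r$ of the center. A uniform grid on the bounding rectangle of that part suffices.
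- Evaluate $U$ within $1/2$ at these points, and move the center to the minimizer $\xi^*$.
- Halve $r$.

To check the invariant, let $\xi$ be live. The first inequality of (5) gives $U(\xi^*)\le R+r+1$. The second then gives $4\|\xi-\xi^*\|\le2R+r+1\le2r$.

After $O(\ell)$ rounds, coordinate $a$ of every live point is confined to a known interval of length at most $\min(1/F,8R/\sigma_a)$. This interval contains $O(\ell_TR)$ multiples of $1/P_a$. So we can list $\tilde O_T(1)$ grid points that include all the live ones. By evaluating $U$ again, we keep all live ones and retain only points with $U\le R+1$.

*Step 3: evaluating the product.* Factors of $\Phi$ may be close to zero, so we use the standard regularized product. Put $u_i=p_i(\zeta_i-1)$, $s_k=\sum_iu_i^k$, and
$$E(z)=\prod_i(1+zu_i)e^{-zu_i}.$$
Then $\Phi=e^{s_1}E(1)$, and $|e^{s_1}|\le1$.

We have $|(1+u)e^{-u}|\le e^{|u|^2/2}$ for all complex $u$. Also $\sum|u_i|^2\le4U^2$, because $p_i\le1/2$. Cauchy's estimate on $|z|=2$ bounds the $k$th Taylor coefficient of $E$ by $e^{8U^2}2^{-k}$. Thus $O(\ell_T)$ coefficients determine $E(1)$ with negligible error. We obtain them from the formal identity
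$$E(z)=\exp\Big(\sum_{k\ge2}(-1)^{k-1}s_kz^k/k\Big).$$
By the binomial theorem, each required $s_k$ is a combination of the sums $\sum_ip_i^k\zeta_i^a$ with $a\le k$. Lemma 7 supplies these.

The required coefficients are polynomials in those sums, of degree $\tilde O_T(1)$ and with coefficients of total modulus $2^{\tilde O_T(1)}$. The sums have modulus at most $n$. Hence $\tilde O_T(1)$ bits of precision suffice. ∎

**Proof of Theorem 1.** Apply Lemma 4 with $M=\lceil10^5\ell_T/\varepsilon\rceil$, and consider
$$\tilde N=\sum_s\nu(s)\Psi(s)=\sum_\theta c_\theta\,\hat\nu(\theta).$$
By Lemmas 4 and 6,
$$\mathbb E|\tilde N-N|\le252N\big(10\ell_T/M+3e^{-\ell_T}\big)+2e^{-\ell}N\le0.04\,\varepsilon N.$$
So $|\tilde N-N|\le\varepsilon N/2$ with probability at least $0.92$. It remains to compute $\tilde N$.

For a bundle $\mathcal B$ of Lemma 3 with label $a$, put $\hat{\mathcal B}(\theta)=\sum_{z\in\mathcal B}\mathrm e(\theta w(z))$ and $t_a=T+\Delta/2+\lambda\rho^2-a$. Completing the square gives
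$$\mathbb E\,g_{t_a}(s+\rho G)=e^{\lambda(s-t_a)+\lambda^2\rho^2/2}\,\omega(a+s).$$
Consequently,
$$\frac{\hat\nu(\theta)}{Ze^{\lambda T}}=e^{\lambda\Delta/2+\lambda^2\rho^2/2}\sum_{\mathcal B}\frac{e^{-\lambda a}\,\hat{\mathcal B}(\theta)}{Z_H}\,J(\theta,t_a).\tag{6}$$
By (3), the coefficients of the values $J(\theta,t_a)$ have total modulus at most $6e$.

The transform of the family of all $k$-subsets of a group is the $k$th elementary symmetric polynomial in the numbers $\mathrm e(\theta w_i)$. Newton's identities compute it from $k$ power sums, which Lemma 7 supplies. By Lemma 3, another $\tilde O(1)$ sums and products give every $\hat{\mathcal B}(\theta)$. These are polynomials of degree at most $\kappa$ in the power sums, with coefficients of total modulus $2^{\tilde O(1)}$. So $\tilde O_T(1)$ bits again suffice.

With Lemma 8, we obtain (6) at all frequencies of $\Psi$, with negligible error, in total time $\tilde O_T(n+1/\varepsilon)$. Only the leading $\tilde O_T(1)$ bits of each random period are needed. Since $\alpha\ge e^{-\ell}$ and $\sum|c_\theta|=O(\ell_T^2)$, the numerical error in $\tilde N/(Ze^{\lambda T})$ can be made at most $\varepsilon\alpha/10$. Finally, multiply by $Ze^{\lambda T}$, computed in floating point to relative error $\varepsilon/10$. Including Lemma 1, the success probability exceeds $0.9$. ∎

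## 6. Removing the dependence on $T$

This section uses only §2. For $y\subseteq B$, put $f(y)=A_H(T-w(y))$, so that $\mathbb E_{\mu_B}f=\alpha$.

Let $Q=e^{O(\ell)}$ be a sufficiently large power of two. For $i\in B$, round $p_i$ down to a multiple $\tilde p_i$ of $1/Q$, changing it by at most $2/Q$. These $p_i$ are at least $1/(4n)$, so the resulting product measure $\tilde\mu$ is pointwise within a factor $1\pm\varepsilon/100$ of $\mu_B$. Thus $\tilde\alpha:=\mathbb E_{\tilde\mu}f=(1\pm\varepsilon/100)\alpha$.

Expand functions in the usual orthonormal product basis $(\chi_S)_{S\subseteq B}$ of $L^2(\tilde\mu)$, with coefficients $\hat f(S)$.

**Lemma 9.** With $\gamma=1/(4\ell)$, we have $\sum_{S\ne\emptyset}\gamma^{|S|}\hat f(S)^2\le70\alpha^2$.

*Proof.* We follow the standard proof of hypercontractivity [O'D], for a restricted class of functions. By Lemma 2, $F=f+\tau$ changes by a factor at most $2$ when one coordinate changes. Put $q=1+1/\ell$.

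Let $h$ be a positive function of one bit with this property, scaled so that $\mathbb Eh=1$. Then $h\le2$. On $[0,2]$, Taylor's theorem gives $t^q\ge1+q(t-1)+\gamma(t-1)^2$. Therefore
$$1+\gamma\operatorname{Var}h\le\mathbb Eh^q\le\|h\|_q^2.$$
Let $\mathsf T$ multiply $\chi_S$ by $\gamma^{|S|/2}$. Write $y=(y',y'')$, with $y''$ the last bit, and let $\mathsf T'$ be the same operator acting on $y'$ only. It is an averaging operator, so it preserves the ratio bound in $y''$. The one-bit inequality, Minkowski's inequality and induction give, in that order,
$$\|\mathsf TF\|_2\le\big\|\|\mathsf T'F\|_{L^q(y'')}\big\|_{L^2(y')}\le\big\|\|\mathsf T'F\|_{L^2(y')}\big\|_{L^q(y'')}\le\|F\|_q.$$
Finally, $F\le2$ and $\mathbb EF\le3\alpha$. So $\|F\|_q^2\le9\alpha^{2/q}\le9e^2\alpha^2$. ∎

### Sampling a product by a difference hash

Split $\mathbb Z_Q$ into $K$ equal intervals, called cells. A random *$K$-scrambling* $h$ permutes the cells uniformly and rotates each by an independent uniform shift. From $\mathbb Z_Q^2$ we keep the pairs with $h(u)-u'\equiv0$. This is the difference hash of [ACP] with bijective components. It is also a Latin hypercube sample, and the next bound is a version of Owen's [O].

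**Lemma 10.** Let $\psi:\mathbb Z_Q^2\to\mathbb R$ have mean $\bar\psi$. For any functions $a,b$ on $\mathbb Z_Q$,
$$\mathbb E_h\Big(\operatorname*{avg}_u\psi(u,h(u))\Big)^2\le\bar\psi^2+\frac1{K-1}\operatorname*{avg}_{u,u'}\big(\psi(u,u')-a(u)-b(u')\big)^2.$$

*Proof.* Let $\psi^\circ$ be the component of $\psi$ orthogonal to all functions of the form $a(u)+b(u')$, and let $V$ be its mean square. It suffices to prove the bound $\bar\psi^2+V/(K-1)$.

Since $h$ is a bijection, the sample average is $\bar\psi+K^{-1}\sum_cY_c$, where $Y_c$ averages $\psi^\circ(u,h(u))$ over cell $c$. We have $\mathbb EY_c=0$, and $\sum_c\mathbb EY_c^2\le KV$ by Jensen's inequality. The matrix $(m_{cd})$ of cell averages of $\psi^\circ$ has zero row and column sums. Hence
$$\sum_{c\ne c'}\mathbb EY_cY_{c'}=\frac{\sum_{c\ne c',\,d\ne d'}m_{cd}m_{c'd'}}{K(K-1)}=\frac{\sum_{c,d}m_{cd}^2}{K(K-1)}\le\frac{KV}{K-1}.$$
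Add the two bounds and divide by $K^2$. ∎

**The tables.** Put $d_0=16\ell$ and $\pi_0=\gamma^2/16$. Let $L$ be the least power of two with $L\ge2d_0/\pi_0$, and $n'$ the least power of two with $n'\ge\max(n,L)$. Put $\eta=10^{-6}\varepsilon^2\pi_0/\log_2n'$.

Take $L$ equal complete binary trees with $n'$ leaves in total. Assign the bulk items to leaves by a uniformly random injection. Each node $v$ receives a table $Y_v$ mapping $\mathbb Z_Q$ to subsets of the set $B_v$ of items below $v$.

- A leaf holding item $i$ lists $\{i\}$ in its first $\tilde p_iQ$ entries and $\emptyset$ elsewhere. An unused leaf lists only $\emptyset$.
- At a node $v$ of height $a$ with children $l,r$, put $Y_v(u)=Y_l(u)\cup Y_r(h_v(u))$. Here $h_v$ is an independent $K_v$-scrambling, and $K_v$ is the least power of two that is at least $5+2^a/(n'\eta)$.

Given the assignment, induction shows that each single entry $Y_v(u)$ has law $\tilde\mu$ restricted to $B_v$.

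We store only the weights $w(Y_v(u))$, as runs of equal values. The map $h_v$ is a translation on each of at most $2K_v$ intervals. So a node has at most $2K_v$ more runs than its children together, and one sweep computes them. At each height, $\sum_vK_v=O(n'+1/\eta)$. All tables therefore take $\tilde O(n+\varepsilon^{-2})$ operations.

Number the roots $1,\dots,L$. Let $\hat\alpha$ be the average of $f(Y_1(u_1)\cup\dots\cup Y_L(u_L))$ over all of $\mathbb Z_Q^L$.

**Lemma 11.** $\mathbb E\hat\alpha=\tilde\alpha$ and $\operatorname{Var}\hat\alpha\le10^{-4}\varepsilon^2\alpha^2$.

*Proof.* Fix the assignment. The roots are independent, so the mean is $\tilde\alpha$. Put $\eta_v=1/(K_v-1)\le1/4$. Define $c_v(\emptyset)=1$, and $c_v(\{i\})=0$ at a leaf. At an internal node, with $S_l=S\cap B_l$ and $S_r=S\cap B_r$, define
$$c_v(S)=c_l(S_l)c_r(S_r)+\eta_v\mathbf 1[S_l\ne\emptyset\ne S_r].$$
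We claim that, for every $\varphi$,
$$\mathbb E\Big(\operatorname*{avg}_u\varphi(Y_v(u))\Big)^2\le\sum_{S\subseteq B_v}c_v(S)\hat\varphi(S)^2.\tag{7}$$
Leaves satisfy this with equality. At an internal node, condition on the children and apply Lemma 10 to $\psi(u,u')=\varphi(Y_l(u)\cup Y_r(u'))$.

The quadratic form $\varphi\mapsto\mathbb E\bar\psi^2$ is the tensor product of the two children's forms. Tensor products preserve the order on positive semidefinite forms, which gives the term $c_lc_r$. Choose $a,b$ to remove all $\chi_S$ with $S$ inside one child. Each pair of entries has the product law, so the expected remaining mean square is $\sum_{S_l\ne\emptyset\ne S_r}\hat\varphi(S)^2$. This proves (7).

Tensoring over the roots and averaging over assignments gives
$$\operatorname{Var}\hat\alpha\le\sum_{S\ne\emptyset}\mathbb E[c(S)]\,\hat f(S)^2,\qquad c(S)=\prod_{r=1}^Lc_r(S\cap B_r).$$
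Let $\eta(i,j)$ be $\eta_v$ at the lowest common ancestor of $i$ and $j$, or $0$ if they lie in different trees. For $S\ne\emptyset$, induction gives
$$c_v(S)\le\tfrac12,\qquad c_v(S)\le\sum_{\{i,j\}\subseteq S}\eta(i,j).$$
The ancestor has height $a$ with probability at most $2^a/n'$, so $\mathbb E\,\eta(i,j)\le\eta\log_2n'$.

Reveal the positions of the elements of $S$ one at a time. Call an element a *repeat* if its tree already holds a revealed element. Each of the first $d_0$ elements is a repeat with conditional probability at most $2d_0/L\le\pi_0$.

If $|S|\ge d_0$, every non-repeat contributes a factor at most $1/2$ to $c(S)$. So $\mathbb Ec(S)\le(3/4)^{d_0}\le e^{-4\ell}$.

If $|S|=d<d_0$, then $c(S)=0$ whenever some tree holds exactly one element of $S$. Otherwise there are at least $d/2$ repeats, in any order. For each pair $\{i,j\}$, reveal that pair first, and take a union bound over which of the remaining elements are repeats. This gives
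$$\mathbb Ec(S)\le\binom d2\,\eta\log_2n'\cdot2^{d-2}\pi_0^{d/2-1}\le10^{-6}\varepsilon^2\gamma^d.$$
Now use Lemma 9, $\sum_S\hat f(S)^2\le1$, and $e^{-4\ell}\le10^{-10}\varepsilon^2\alpha^2$. ∎

**Proof of Theorem 2.** Give entry $u$ of root $r$ weight $s_r(u)=w(Y_r(u))$ and mass $e^{\lambda s_r(u)}/Q$. Let $\mathcal M$ be the mass of the elements of $\mathcal Z\times\mathbb Z_Q^L$ with total weight at most $T$. By (1) and (2),
$$\Big|\frac{\mathcal M}{Z_He^{\lambda T}}-\hat\alpha\Big|\le e^{-\ell}\alpha.$$
By Lemma 11 and Chebyshev's inequality, $Z_B\mathcal M=(1\pm\varepsilon/3)N$ with probability at least $0.99$. We estimate $\mathcal M$ by sampling from a slightly larger set, as in [D].

Given the assignment, each $\lambda s_r(u)$ is a sum of at most $n$ independent terms in $[0,\ell]$, with mean independent of $u$. By Hoeffding's inequality and a union bound, with probability $0.99$ each function $\lambda s_r$ varies by only $O(\ell^2\sqrt n)$. Abort otherwise. Then $\ln(\text{total mass}/\text{least mass})=\tilde O(\sqrt n)$ for every table and every partial product.

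The runs of a table form a $1$-summary. Start from the summary of Lemma 3. For each root in turn, compress its table, take the product with the current summary, and compress again, always with $\delta=1/(2L)$. Compressed summaries have $\tilde O(\sqrt n)$ bundles, so each product costs $\tilde O(n)$. The result is a $6e$-summary.

The bundles with label at most $T$ contain every element of weight at most $T$. Their total mass is known and is at most $6e\mathcal M$. We can sample from them in proportion to mass in $\tilde O(1)$ operations, by descending through the $\tilde O(1)$ stages of the construction and using stored prefix sums at each union. Checking the true weights of $O(\varepsilon^{-2})$ samples estimates $\mathcal M$ within $1\pm\varepsilon/4$ with probability $0.99$.

Masses are positive and are only added, multiplied and compared. Floating point with $\tilde O(1)$ bits therefore changes the summary factor by at most a constant, and the estimate and sampling probabilities by a factor $1\pm\varepsilon/100$. We output $Z_B$ times the estimate. The total cost is $\tilde O(n+\varepsilon^{-2})$ word operations, and the success probability exceeds $0.9$. ∎

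## References

- [ACP] R. R. Amossen, A. Campagna, R. Pagh. Better size estimation for sparse matrix products. RANDOM 2010; arXiv:1006.4173.
- [AD] C. Anderson, M. D. Dahleh. Rapid computation of the discrete Fourier transform. SIAM J. Sci. Comput., 1996.
- [CM] G. Cormode, S. Muthukrishnan. An improved data stream summary: the count-min sketch and its applications. J. Algorithms, 2005.
- [CMMZ] L. Chen, B. Ma, Y. Mao, G. Zhang. Approximately counting knapsack solutions in almost linear time. arXiv:2611.41067.
- [D] M. Dyer. Approximate counting by dynamic programming. STOC 2003.
- [FJ] W. Feng, C. Jin. Approximately counting knapsack solutions in subquadratic time. SODA 2025; arXiv:2410.22267.
- [G+] P. Gopalan, A. Klivans, R. Meka, D. Štefankovič, S. Vempala, E. Vigoda. An FPTAS for #Knapsack and related counting problems. FOCS 2011.
- [GMW] P. Gawrychowski, L. Markin, O. Weimann. A faster FPTAS for #Knapsack. ICALP 2018.
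- [HIKP] H. Hassanieh, P. Indyk, D. Katabi, E. Price. Nearly optimal sparse Fourier transform. STOC 2012.
- [JPS] C. Jin, J. Park, B. Saha. Faster deterministic approximation for counting knapsack. arXiv:2610.14595.
- [MS] B. Morris, A. Sinclair. Random walks on truncated cubes and sampling 0-1 knapsack solutions. SIAM J. Comput., 2004.
- [O] A. B. Owen. Monte Carlo variance of scrambled net quadrature. SIAM J. Numer. Anal., 1997.
- [O'D] R. O'Donnell. *Analysis of Boolean Functions.* Cambridge University Press, 2014.
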